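\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{{\bf G}}
\newcommand{\g}{\mathfrak g}
\newcommand{\gm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\ess}{\operatorname{ess}}
\newcommand{\dist}{\operatorname{dist}}

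\title{Absolute continuity of arithmetic quantum limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\psi_j$ be Hecke eigenfunctions on a congruence quotient of a semisimple group, of Arthur type at one good prime. We prove that every limit of the measures $|\psi_j|^2 dx$ is absolutely continuous. In particular, holomorphic Siegel eigenforms of any degree cannot scar on a set of measure zero. We also obtain quantum unique ergodicity for forms of arbitrary $K$-type on division algebras of odd prime degree.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec1}

Let $\bG$ be a simply connected, $\Q$-almost simple group over $\Q$, let $K_f \subset \bG(\A_f)$ be a compact open subgroup, and let $X = \bG(\Q) \backslash \bG(\A) / K_f$. If $G = \bG(\R)$ is noncompact, then $X$ is the quotient of $G$ by a congruence lattice. Fix a good prime $p$, meaning a large unramified prime at which $\bG$ splits (the definitions are in Section \ref{sec2}). Let $\psi_j \in L^2(X)$ be a sequence of eigenfunctions of the Hecke operators at $p$, with $\| \psi_j \|_2 = 1$. We impose no condition at the real place. A quantum limit is a weak-$*$ limit of a subsequence of the measures $|\psi_j|^2 dx$.

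The question of whether a quantum limit can have a singular part, or scar, goes back to Rudnick and Sarnak \cite{RS}. For Maass forms the limit lifts to a measure invariant under a split torus, and measure rigidity applies. This has given equidistribution on congruence surfaces \cite{Li}, on division algebras of prime degree when the spectral parameter is non-degenerate \cite{SV}, on hyperbolic 3-manifolds \cite{SS}, and for Pitale lifts in dimension 4 \cite{dFS}. For holomorphic forms there is no such invariance. Their equidistribution is known on $GL_2$ \cite{HS, Ma1}. In higher degree it is a conjecture of Cogdell and Luo \cite{CoL}, and the strongest result we know of is that of J\"a\"asaari, Lester, and Saha \cite{JLS}, who treat Saito--Kurokawa lifts under GRH. Arguments that use only the Hecke operators \cite{BL, BrL, SV, SS} have excluded concentration on certain thin sets, such as subvarieties with small stabilizers. As is explained in \cite{dFS}, the orbit of one large subgroup is already an obstacle to them. Our main result applies to every set of measure zero.

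\begin{theorem}
\label{main}
Assume one of the following.
\begin{enumerate}
\item[(a)] The Satake parameters of the $\psi_j$ at $p$ are of Arthur type.
\item[(b)] Every proper connected $\Q$-subgroup of $\bG$ is solvable.
\end{enumerate}
Then every quantum limit is absolutely continuous with respect to Haar measure.
\end{theorem}

Condition (a) includes the tempered case, and Arthur's conjectures predict that it always holds. It is not known for general Maass forms. For Siegel eigenforms of large weight it follows from Arthur's classification \cite{Ar} and the Ramanujan conjecture for the constituents of the parameter \cite{Cl}; see Chapter 8 of \cite{ChL}. Lifting these forms to $Sp_{2n}(\Z) \backslash Sp_{2n}(\R)$, we obtain the answer to the scarring question for them.

\begin{cor}
\label{siegel}
Let $n \ge 1$, and let $F_j$ be holomorphic cuspidal Hecke eigenforms for $Sp_{2n}(\Z)$ of weight $k_j \to \infty$ and Petersson norm 1. Every weak-$*$ limit of $(\det \operatorname{Im} \tau)^{k_j} |F_j(\tau)|^2 d\textup{vol}(\tau)$ is absolutely continuous.
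\end{cor}

We do not prove that the density is constant, nor do we exclude escape of mass, so the conjecture of \cite{CoL} remains open. On the other hand, an absolutely continuous measure that is invariant under any unbounded one parameter subgroup is a multiple of Haar measure. This gives the following result, whose proof needs no classification of measures. Let $K_\infty \subset G$ be a maximal compact subgroup.

\begin{cor}
\label{que}
Assume (a) or (b). Suppose that each $\psi_j$ has an infinitesimal character and lies in one $K_\infty$-type, and that the Laplace eigenvalues of the $\psi_j$ tend to infinity. Suppose either that every simple factor of $\textup{Lie}(G)$ is complex or is $\mathfrak{sl}_n(\R)$ with $n$ odd, or that the $\psi_j$ are $K_\infty$-invariant. Then every quantum limit is a multiple of Haar measure.
\end{cor}

If $\bG$ is the norm one group of a division algebra of odd prime degree over $\Q$, then $X$ is compact and (b) holds \cite{GG}. In this case Corollary \ref{que} gives $|\psi_j|^2 dx \to dx$ for all infinitesimal characters and all $K_\infty$-types, with no condition on the Hecke eigenvalues. This includes cohomological forms of growing weight.

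\subsection{Outline of the proof}

Write $X = Y / K_p$, where $Y = \Lambda \backslash (G \times G_p)$ and $\Lambda$ is a $p$-arithmetic subgroup of $\bG(\Q)$. Suppose that a quantum limit has a singular part.

The first step does not involve eigenfunctions. We show in Proposition \ref{boundary} that any singular measure $m$ on $G$ admits a $\Lambda$-equivariant boundary map, defined $m$-almost everywhere, with values in the probability measures on a finite union of $p$-adic projective spaces $\bP(V)$. This is a form of amenability in the sense of Zimmer \cite{Zi}, taken relative to the proper subgroups of $\bG$. If there is no such map, the Hahn--Banach theorem produces a random walk on $G$ that preserves $m$ and escapes from subgroups exponentially fast. Its steps lie in $\Lambda$, and their law depends on the current position. Because $m$ is singular, smoothings of $\sqrt{m}$ give almost invariant functions of arbitrarily high frequency. At high frequency, however, the dependence on the position can be frozen, and the method of Bourgain and Gamburd \cite{BG} shows that there are no such functions.

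Our use of that method follows Benoist and de Saxc\'e \cite{BdS}, and is closest to the restricted spectral gap theorem of Boutonnet, Ioana, and Salehi Golsefidy \cite{BIS}. It rests on the product theorem of He and de Saxc\'e \cite{HdS}. To pass from neighbourhoods of subgroups to the subgroups themselves we use a diophantine argument of Silberman and Venkatesh, in the form given by Marshall \cite[Lemma 4.6]{Ma2}.

The second step takes place at $p$. The boundary map lifts the singular part of any measure on $Y$ to $Y \times \bP(V)$. The representation $V$ determines an Iwahori operator $U$, which is $q^{-1/2}$ times a sum of $q$ translations, and condition (a) gives a relation
\[
\prod_i (1 - z_i U) \psi_j \to 0, \qquad |z_i| \le 1.
\]
There is an open set $\cO \subset \bP(V)$ on which $U$ does not increase mass, while the relation says that $U$ cannot decrease it. We therefore have equality in the Cauchy--Schwarz inequality. This makes a nonzero singular measure stationary under a Hecke operator, which contradicts the equidistribution of Hecke points. The sizes of the subgroups of $\bG$ play no role in either step.

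\section{Notation}
\label{sec2}

We write $A \ll B$ or $A = O(B)$ if $|A| \le CB$ for a constant $C$. The space of Borel probability measures on a compact space $Z$ is denoted by $\Prob(Z)$.

\subsection{Adelic quotients}

Let $G_p = \bG(\Q_p)$. We call $p$ good if $\bG$ splits over $\Q_p$, if $K_f = K_p K^p$ with $K_p \subset G_p$ hyperspecial, and if $p > p_0$. Here $p_0$ is the constant of Lemma \ref{geometry}, which depends only on the absolute root system of $\bG$. Good primes have positive density. We choose a Chevalley model with $K_p = \bG(\Z_p)$.

Let $\Lambda$ be the group of elements of $\bG(\Q)$ whose finite components away from $p$ lie in $K^p$. Strong approximation gives
\[
Y := \bG(\Q) \backslash \bG(\A) / K^p = \Lambda \backslash (G \times G_p).
\]
It also shows that each simple factor of $G_p$ acts ergodically on $Y$, and that each noncompact simple factor of $G$ acts ergodically on $X$. We give $Y$ its invariant probability measure, and regard functions and measures on $X$ as $K_p$-invariant ones on $Y$. We let $G_p$ act on the left by $g \cdot y = y g^{-1}$, and write $gf$ and $g\nu$ for the resulting actions on functions and measures.

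\subsection{Lie groups and subalgebras}

The group $G$ is connected and semisimple. Let $\g$ be its Lie algebra and $d$ its dimension. We give $G$ the left invariant metric defined by the Killing form and the Cartan involution of $K_\infty$, and let $\Delta \ge 0$ be the Laplacian. The open ball of radius $r$ about the identity is $B_r$, and $|A|$ is the Haar measure of $A \subset G$. Thus $AB_r$ is the $r$-neighbourhood of $A$.

Let $E \subset \operatorname{End}(\operatorname{Lie} \bG)$ be the $\Q$-algebra spanned by $\Ad \bG(\Q)$. As $\bG(\Q)$ is Zariski dense, $\Ad G$ spans $E \otimes \R$ and $\Ad G_p$ spans $E \otimes \Q_p$. For a proper subalgebra $E' \subset E$ containing 1, we define
\[
\Lambda(E') = \{ \gamma \in \Lambda : \Ad \gamma \in E' \}.
\]
This group lies in a proper $\Q$-subgroup of $\bG$. We call a compact metrizable $G_p$-space $Z$ admissible if every $\Lambda(E')$ has a fixed point in $Z$.

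\subsection{Hecke algebras}

Fix a split maximal torus of the Chevalley model and a system of positive roots. Let $I \subset K_p$ be the preimage of the Borel subgroup of $\bG(\F_p)$ that corresponds to the \emph{negative} roots. If $a$ lies in the torus, we define an operator on $I$-invariant vectors by
\[
U_a f = [IaI : I]^{-1/2} \sum_{g \in IaI/I} gf.
\]

A Satake parameter $s$ in the dual group $\widehat{G}$ is of Arthur type if
\[
s = s_0 \, \xi( \operatorname{diag}(p^{1/2}, p^{-1/2}) ),
\]
where $\xi : SL_2(\C) \to \widehat{G}$ is an algebraic homomorphism, and $s_0$ lies in a compact subgroup and commutes with the image of $\xi$. These parameters form a compact set of semisimple conjugacy classes. We write $\pi_s$ for the irreducible unramified representation with parameter $s$, $\varphi_s$ for its spherical function, and $\Xi$ for the Harish-Chandra function of $G_p$.

\subsection{Square roots of measures}
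\label{sec24}

For finite positive measures $\nu, \nu_1, \ldots, \nu_n$ and constants $c_i \ge 0$, the inequality
\begin{equation}
\label{sqrt}
\sqrt{\nu} \le \sum c_i \sqrt{\nu_i}
\end{equation}
refers to densities with respect to any dominating measure. It is equivalent to the inequalities $\nu \le \sum c_i^2 t_i^{-1} \nu_i$ for all positive rationals $t_i$ with sum 1. It follows that (\ref{sqrt}) is preserved by weak-$*$ limits, and by positive linear maps of measures.

\section{Iwahori operators}
\label{sec3}

This section contains the two local facts that we need at $p$. The first is the source of our Hecke relation.

\begin{lemma}
\label{eigen}
If $s$ is of Arthur type, every eigenvalue of $U_a$ on $\pi_s^I$ has absolute value at least 1.
\end{lemma}

\begin{proof}
The Iwahori--Matsumoto involution $T_w \mapsto (-p)^{\ell(w)} T_{w^{-1}}^{-1}$ of the Iwahori--Hecke algebra takes $U_a$ to $\pm U_{a^{-1}}^{-1}$. It is a standard consequence of the Kazhdan--Lusztig classification that, when $s$ is of Arthur type, the twist of $\pi_s^I$ by this involution is the space of $I$-fixed vectors in a tempered representation. See \cite{KL, BM}, and \cite{Re} for groups with disconnected centre. On a tempered module, $U_{a^{-1}}^k = U_{a^{-k}}$ has norm $\ll [Ia^{-k}I : I]^{1/2} \, \Xi(a^{-k})$, which is bounded by a polynomial in $k$. The eigenvalues of $U_{a^{-1}}$ on such a module therefore have absolute value at most 1.
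\end{proof}

We next construct an admissible space. Let $G_p$ act on $E \otimes \Q_p$ by left multiplication, and fix a decomposition of the exterior algebra of $E \otimes \Q_p$ into irreducible representations. Let $Z_0$ be the disjoint union of the projective spaces $\bP(V)$, taken over the nontrivial summands $V$.

\begin{lemma}
\label{admissible}
The space $Z_0$ is admissible.
\end{lemma}

\begin{proof}
The line $\bigwedge^{\dim E'} (E' \otimes \Q_p)$ is preserved by $\Lambda(E')$. It is not preserved by $G_p$, for otherwise $E'$ would be a left ideal containing 1. Its projection to some nontrivial summand is therefore nonzero, and is a fixed point of $\Lambda(E')$.
\end{proof}

Fix one of these summands $V$, and let $\chi$ be its highest weight. Let $v_0$ be a highest weight vector, and $v_0^*$ the corresponding coordinate in the weight decomposition. Let $V_0$ be the $\Z_p$-lattice generated by $v_0$ under the divided powers of the Chevalley root vectors $X_\alpha$. Define
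\[
\cO = \{ [v] \in \bP(V) : v \in V_0, \; v_0^*(v) = 1 \}.
\]
Let $MN$ be the parabolic subgroup that stabilizes $[v_0]$, and let $\overline{N}$ be the opposite unipotent radical. Choose $a$ in the torus with $\alpha(a) = 1$ for the roots of $M$, and $|\alpha(a)|_p < 1$ for the roots of $N$. The Iwahori factorization gives
\begin{equation}
\label{cosets}
IaI = \coprod_{i=1}^q n_i a I, \qquad Ia^{-1}I = \coprod_{i=1}^q \overline{n}_i a^{-1} I,
\end{equation}
where $n_i \in I \cap N$, $n_1 = 1$, and the $\overline{n}_i \in I$ represent $\overline{N}(\Z_p) / a^{-1} \overline{N}(\Z_p) a$.

\begin{lemma}
\label{geometry}
There is $p_0$, depending only on the root system, such that the following hold for $p > p_0$.
\begin{enumerate}
\item[(i)] $\cO$ is $I$-invariant, and $K_p \cO = \bP(V)$.
\item[(ii)] The $q$ sets $\overline{n}_i a^{-1} \cO$ are disjoint and contained in $\cO$.
\end{enumerate}
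\end{lemma}

\begin{proof}
The weight $\chi$ lies in a finite set determined by the root system. We may therefore choose $p_0$ so that $V_0 / pV_0$ is irreducible under $\bG(\F_p)$, and $0 < \langle \chi, \alpha^\vee \rangle < p$ for every root $\alpha$ of $N$. The group $I$ preserves the line spanned by $v_0^*$ modulo $p$, and so preserves $\cO$. If $v \in V_0 \setminus pV_0$, irreducibility gives $k \in K_p$ such that $v_0^*(kv)$ is a unit. This proves (i).

Up to a scalar, $a^{-1}$ fixes $v_0$ and multiplies the other weight spaces by elements of $\Z_p$. Hence $a^{-1} \cO \subseteq \cO$. To prove disjointness, it suffices to show that if $\overline{n} \in \overline{N}$ and $\overline{n} \cO$ meets $\cO$, then $\overline{n} \in \overline{N}(\Z_p)$. As $\overline{N}$ fixes $v_0^*$, there is $v \in V_0$ with $v_0^*(v) = 1$ and $\overline{n} v \in V_0$. Write $\overline{n} = \prod \exp( t_\alpha X_{-\alpha})$, and suppose that $\alpha$ has minimal height among the roots with $t_\alpha \notin \Z_p$. The component of $\overline{n} v$ of weight $\chi - \alpha$ lies in $t_\alpha X_{-\alpha} v_0 + V_0$, because all its other terms involve only roots of smaller height. Hence $t_\alpha X_{-\alpha} v_0 \in V_0$. Applying $X_\alpha$ gives $t_\alpha \langle \chi, \alpha^\vee \rangle \in \Z_p$, which is a contradiction.
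\end{proof}

\section{Propagation of singular mass}
\label{sec4}

In this section we deduce Theorem \ref{main} from the following proposition, which is proved in Sections \ref{sec5} and \ref{sec6}.

\begin{prop}
\label{boundary}
Let $Z$ be admissible, and let $m$ be a probability measure on $G$ that is singular with respect to Haar measure. There are a left $\Lambda$-invariant Borel set $G_0 \subset G$ with $|G_0| = 0$ and $m(G_0) = 1$, and a Borel map $\eta : G_0 \to \Prob(Z)$, such that $\eta(\gamma x) = \gamma \eta(x)$ for all $\gamma \in \Lambda$ and $x \in G_0$.
\end{prop}

Suppose that $\mu$ is a quantum limit that is not absolutely continuous. After passing to a subsequence, we may assume that $|\psi_j|^2 dy \to \mu$, and that the Satake parameters $s_j$ converge to a parameter $s$. As $\varphi_{s_j} \to \varphi_s$ pointwise, $\pi_s$ is unitary.

\begin{lemma}
\label{lift}
Let $Z$ be admissible. There is a positive, linear, $G_p$-equivariant map $\nu \mapsto \widetilde{\nu}$ from finite measures on $Y$ to finite measures on $Y \times Z$, such that $\widetilde{\mu} \neq 0$ and the projection of every $\widetilde{\nu}$ to $Y$ is singular.
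\end{lemma}

\begin{proof}
On each set $G \times hK_p$, the lift of $\mu$ to $G \times G_p$ is the product of a measure on $G$ with Haar measure on $hK_p$. One of these measures on $G$ has a nonzero singular part. Apply Proposition \ref{boundary} to a probability measure equivalent to that part. The set $Y_0 = \Lambda \backslash (G_0 \times G_p)$ is $G_p$-invariant and Haar null, and $\mu(Y_0) > 0$. For $y = \Lambda(x,h) \in Y_0$, the measure $\eta_y = h^{-1} \eta(x)$ is well defined and satisfies $\eta_{g \cdot y} = g \eta_y$. We may take
\[
\widetilde{\nu} = \int_{Y_0} \delta_y \times \eta_y \, d\nu(y). \qedhere
\]
\end{proof}

\begin{lemma}
\label{arthur}
The parameter $s$ is of Arthur type.
\end{lemma}

\begin{proof}
This is clear in case (a). In case (b), the groups $\Lambda(E')$ are virtually solvable, and hence amenable. If $\cF$ is the flag variety of $G_p$, it follows that $Z = \Prob(\cF)$ is admissible. The Hecke eigenvalue equation and Section \ref{sec24} give
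\[
|\varphi_s(g)| \sqrt{\mu} \le \frac{1}{[K_p g K_p : K_p]} \sum_{h \in K_p g K_p / K_p} \sqrt{h\mu}.
\]
The map $\nu \mapsto \int z \, d\widetilde{\nu}(y,z)$ is positive, linear, and equivariant. It takes $\mu$ to a positive multiple of the $K_p$-invariant probability measure $\omega$ on $\cF$, so the same inequality holds for $\omega$. Integrating against $\sqrt{\omega}$ gives $|\varphi_s| \le \Xi$. Therefore $\pi_s$ is tempered, and $s$ lies in a compact subgroup of $\widehat{G}$.
\end{proof}

We now apply Lemma \ref{lift} with $Z = Z_0$, and choose $V$ so that $\widetilde{\mu}(Y \times \bP(V)) > 0$. Let $\cO$ and $a$ be as in Section \ref{sec3}. As $\widetilde{\mu}$ is $K_p$-invariant, Lemma \ref{geometry} (i) gives
\begin{equation}
\label{positive}
\widetilde{\mu}(Y \times \cO) > 0.
\end{equation}
By Lemmas \ref{eigen} and \ref{arthur}, there are $z_1, \ldots, z_r \in \C$ with $|z_l| \le 1$ such that $\prod (1 - z_l U_a)$ annihilates $\pi_s^I$. Define
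\[
\psi_j^0 = \psi_j, \qquad \psi_j^l = (1 - z_l U_a) \psi_j^{l-1} \quad (1 \le l \le r).
\]
These functions are $I$-invariant and bounded in $L^2(Y)$. The quantity $\| \psi_j^r \|_2^2$ is a fixed linear combination of values of $\varphi_{s_j}$. It converges to the corresponding quantity for the spherical vector of $\pi_s$, which is zero.

Pass to a subsequence along which $|\psi_j^l|^2 dy$ has a limit $\mu_l$ for every $l$. Then $\mu_0 = \mu$ and $\mu_r = 0$. By (\ref{positive}), there is $l$ such that $\widetilde{\mu}_{l-1}$ gives positive mass to $Y \times \cO$ and $\widetilde{\mu}_l$ does not. The definition of $\psi_j^l$, together with (\ref{cosets}) and Section \ref{sec24}, gives
\[
\sqrt{\widetilde{\mu}_{l-1}} \le \sqrt{\widetilde{\mu}_l} + q^{-1/2} \sum_{i=1}^q \sqrt{ n_i a \widetilde{\mu}_{l-1} }.
\]
Let $\theta$ and $\theta'$ be the restrictions of $\widetilde{\mu}_{l-1}$ to $Y \times \cO$ and $Y \times a^{-1} \cO$. The measure $\theta$ is nonzero and $I$-invariant. If we restrict the last inequality to $Y \times \cO$ and use $n_i \cO = \cO$, we obtain
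\begin{equation}
\label{CS}
\theta \le \frac{1}{q} \Big( \sum_{i=1}^q \sqrt{ n_i a \theta' } \Big)^2 \le \sum_{i=1}^q n_i a \theta'.
\end{equation}
In the other direction, Lemma \ref{geometry} (ii) and the $I$-invariance of $\theta$ give
\begin{equation}
\label{packing}
\theta \ge \sum_{i=1}^q \overline{n}_i \theta'.
\end{equation}
The right hand sides of (\ref{CS}) and (\ref{packing}) have the same total mass, so all of these inequalities are equalities. Equality in the Cauchy--Schwarz step of (\ref{CS}) means that the measures $n_i a \theta'$ coincide, and hence that $\theta = q \, a\theta'$. Substituting this into (\ref{packing}) gives
\[
\theta = \frac{1}{q} \sum_{i=1}^q \overline{n}_i a^{-1} \theta.
\]

Let $\nu$ be the projection of $\theta$ to $Y$, and let $\omega_k$ be the uniform probability measure on $I a^{-k} I$. We have shown that $\nu = \omega_1 * \nu$. As $\omega_k = \omega_1^{*k}$, for $\phi \in C_c(Y)$ we have
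\[
\nu(\phi) = \nu(\phi_k), \qquad \phi_k(y) = \int \phi(g \cdot y) \, d\omega_k(g).
\]
The Howe--Moore theorem implies that $\phi_k$ converges weakly in $L^2(Y)$ to the constant $\int \phi \, dy$. The $\phi_k$ are uniformly bounded. They are also equicontinuous, because they are $I$-invariant and the averaging commutes with right translation by $G$. The convergence is therefore pointwise, and $\nu(\phi) = \nu(Y) \int \phi \, dy$. Thus $\nu$ is a nonzero multiple of Haar measure, whereas Lemma \ref{lift} says that it is singular. This contradiction proves Theorem \ref{main}.

\section{Constructing boundary maps}
\label{sec5}

We now prove Proposition \ref{boundary}. Fix an admissible space $Z$. By a kernel we mean a bounded Borel function $b : G \times \Lambda \to [0, \infty)$ that vanishes for all but finitely many $\gamma$ and satisfies $b(x, \gamma) = b(\gamma x, \gamma^{-1})$. It defines self-adjoint operators
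\[
bf(x) = \sum_\gamma b(x,\gamma) f(\gamma x), \qquad bf(x,z) = \sum_\gamma b(x,\gamma) f(\gamma x, \gamma z)
\]
on $L^2(G)$ and $L^2(G \times Z)$, where $G$ has Haar measure and $Z$ has \emph{counting} measure. Let $\| b \|_Z$ be the norm of the second operator, which is monotone in $b$. Let $\ess(b)$ be the supremum of $\limsup \langle bf_i, f_i \rangle$ over all sequences of unit vectors $f_i \in L^2(G)$ that tend weakly to zero.

Throughout, $S$ denotes a finite symmetric subset of $\Lambda$ containing 1. For $c > 0$ and $n \ge 1$, we say that $b$ has type $(S,c,n)$ if it is supported on $G \times S^n$ and
\begin{equation}
\label{type}
\sup_x \sum_\gamma b(x,\gamma) \le 1, \qquad \| b \|_Z \le e^{-cn}.
\end{equation}
The following upper bound is proved in Section \ref{sec6}.

\begin{prop}
\label{essbound}
There is $\epsilon = \epsilon(S,c) > 0$ such that $\ess(b) \le e^{-\epsilon n}$ for every $n$ and every smooth, compactly supported kernel $b$ of type $(S,c,n)$.
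\end{prop}

After replacing $m$ by a convex combination of all its translates, we may assume that it is quasi-invariant under $\Lambda$. Define $w(x,\gamma) > 0$ by $m(\gamma A) = \int_A w(x,\gamma) \, dm(x)$, and set
\[
\cA(b) = \sum_\gamma \int b(x,\gamma) \sqrt{w(x,\gamma)} \, dm(x).
\]
The singularity of $m$ enters through the next lemma.

\begin{lemma}
\label{lower}
If $b$ is a continuous kernel of compact support, then $\ess(b) \ge \cA(b)$.
\end{lemma}

\begin{proof}
Let $f_r(x) = ( m(xB_r) / |B_r| )^{1/2}$. These are unit vectors in $L^2(G)$. As $m$ is singular, they tend to zero Haar almost everywhere as $r \to 0$, and hence weakly. Cauchy--Schwarz gives
\[
f_r(x) f_r(\gamma x) \ge \frac{1}{|B_r|} \int_{xB_r} \sqrt{w(y,\gamma)} \, dm(y).
\]
Multiplying by $b(x,\gamma)$ and integrating gives $\liminf \langle b f_r, f_r \rangle \ge \cA(b)$.
\end{proof}

Assume from now on that no Borel map $\eta : G \to \Prob(Z)$ is equivariant $m$-almost everywhere. We shall construct a kernel that contradicts the last two results.

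Given $S$, define transition probabilities by $P(x,s) = \min( 1, w(x,s) ) / \# S$ for $s \in S \setminus \{1\}$, with $P(x,1)$ chosen so that $\sum_s P(x,s) = 1$. They are positive, and almost everywhere they satisfy
\begin{equation}
\label{reversible}
P(x,s) = w(x,s) P(sx, s^{-1}).
\end{equation}
In other words, the measure $P(x,s) \, dm(x)$ on $G \times S$ is invariant under $(x,s) \mapsto (sx, s^{-1})$. We call a function $u$ on $G \times Z \times S$ a flow if it is real, bounded, and continuous, and satisfies $u(sx, sz, s^{-1}) = -u(x,z,s)$. For a flow $u$, define
\begin{equation}
\label{Rdef}
R(x) = \max_{z \in Z} \sum_{s \in S} P(x,s) e^{-u(x,z,s)}.
\end{equation}

\begin{lemma}
\label{flow}
There are a set $S$ and a flow $u$ such that $\int \log R \, dm < 0$.
\end{lemma}

\begin{proof}
The maps $\eta : G \to \Prob(Z)$, taken modulo $m$-null sets, form a weak-$*$ compact convex subset $\cM$ of the dual of $L^1(m; C(Z))$. For a flow $u$, let $Du(x,z) = \sum_s P(x,s) u(x,z,s)$. The flows are the functions $h(x,z,s) - h(sx,sz,s^{-1})$ with $h$ bounded and continuous, and for such a flow (\ref{reversible}) gives
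\[
\langle \eta, Du \rangle = \sum_{s \in S} \int P(x,s) \big\langle \eta(x) - s^{-1} \eta(sx), \, h(x, \cdot, s) \big\rangle \, dm(x).
\]
It follows that $\eta$ is equivariant under $S$ if and only if it annihilates every $Du$. This is a closed condition, so by compactness there is an $S$ for which no $\eta \in \cM$ satisfies it.

By the Hahn--Banach theorem, some element of $L^1(m; C(Z))$ is at least 2 on $\cM$ and vanishes on the annihilator of $\{ Du \}$. This element is a norm limit of functions $Du$, so there is a flow with $\langle \eta, Du \rangle \ge 1$ on $\cM$. Taking $\eta(x)$ to be a point mass at a minimum of $Du(x, \cdot)$ gives $\int \min_z Du(x,z) \, dm(x) \ge 1$. If we replace $u$ by $tu$ in (\ref{Rdef}), we have $\log R(x) \le -t \min_z Du(x,z) + O(t^2)$, and it suffices to take $t > 0$ small.
\end{proof}

Fix $S$ and $u$ as in Lemma \ref{flow}, and define $c > 0$ by $\int \log R \, dm = -2c$.

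\begin{lemma}
\label{kernel}
For every $\epsilon > 0$, there are $n$ and a smooth, compactly supported kernel $b$ of type $(S,c,n)$ with $\cA(b) > e^{-\epsilon n}$.
\end{lemma}

\begin{proof}
Given $x_0 = x \in G$ and $s_1, \ldots, s_n \in S$, let $x_i = s_i x_{i-1}$ and
\[
P^+ = \prod_{i=1}^n P(x_{i-1}, s_i), \quad P^- = \prod_{i=1}^n P(x_i, s_i^{-1}), \quad Q = \prod_{i=1}^n \sqrt{R(x_{i-1}) R(x_i)}.
\]
Define
\begin{equation}
\label{bdef}
b(x,\gamma) = \sum_{s_n \cdots s_1 = \gamma} \min \big( P^+, \, P^-, \, e^{-cn} Q^{-1} \sqrt{P^+ P^-} \big).
\end{equation}
Reversing paths shows that $b$ is a kernel, and the first inequality of (\ref{type}) is clear. For the second, note that $b$ is at most $e^{-cn}$ times the kernel of the $n$th power of
\[
b'(x,s) = \left( \frac{P(x,s) P(sx, s^{-1})}{R(x) R(sx)} \right)^{1/2}.
\]
As in the argument of Gabber and Galil \cite{GaG}, we have
\[
2 b'(x,s) |f(x,z) f(sx,sz)| \le \frac{P(x,s) e^{-u(x,z,s)}}{R(x)} |f(x,z)|^2 + \frac{P(sx,s^{-1}) e^{-u(sx,sz,s^{-1})}}{R(sx)} |f(sx,sz)|^2.
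\]
Summing over $s$ and integrating over $G \times Z$ gives $\| b' \|_Z \le 1$. Hence $b$ has type $(S,c,n)$. We did not use (\ref{reversible}) here, so the same is true for any transition probabilities $P$, provided that $R$ is defined by (\ref{Rdef}).

Now consider the stationary Markov chain $(x_i)$ with initial law $m$ and transition probabilities $P$. Let $W_n = w(x_0, s_n \cdots s_1) = \prod w(x_{i-1}, s_i)$, so that $P^+ = W_n P^-$. When $Q \le e^{-cn}$, the minimum in (\ref{bdef}) is $P^+ \min(1, W_n^{-1})$. Therefore
\begin{equation}
\label{expect}
\cA(b) \ge \mathbb{E} \big[ e^{-|\log W_n| / 2} \, 1_{Q \le e^{-cn}} \big].
\end{equation}
By the ergodic theorem, $n^{-1} \log Q$ converges almost surely to a bounded random variable with mean $-2c$. The probability that $Q \le e^{-cn}$ is thus bounded below as $n \to \infty$.

The increments of $\log W_n$ are integrable, because $\min(1,w) |\log w| \le 1 + w$. Any bounded shift invariant function of a stationary Markov chain has the form $h(x_0)$, with $h(x_0) = h(x_1)$ almost surely. By (\ref{reversible}) and $w(sx, s^{-1}) = w(x,s)^{-1}$, we have $\mathbb{E}[ h(x_0) \log w(x_0, s_1) ] = 0$ for all such $h$. The ergodic theorem now gives $n^{-1} \log W_n \to 0$ almost surely, and (\ref{expect}) gives $\cA(b) > e^{-\epsilon n}$ for large $n$.

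Fix such an $n$. Choose continuous transition probabilities that converge to $P$ almost everywhere with respect to $m$. The kernels (\ref{bdef}) formed from them are continuous and of type $(S,c,n)$. They converge to $b$ almost everywhere because $m$ is quasi-invariant, so one of them still has $\cA > e^{-\epsilon n}$. We finish by approximating this kernel from below by nonnegative smooth functions of compact support, and averaging over $(x,\gamma) \mapsto (\gamma x, \gamma^{-1})$, which does not change $\cA$.
\end{proof}

Lemmas \ref{lower} and \ref{kernel} contradict Proposition \ref{essbound}. There is therefore a map $\eta$ that is equivariant almost everywhere. Choose a Haar null Borel set of full $m$-measure on which all the equivariance relations hold, and let $G_0$ be the intersection of its $\Lambda$-translates. This proves Proposition \ref{boundary}.

\section{Bounds at high frequency}
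\label{sec6}

It remains to prove Proposition \ref{essbound}. In this section $H$ denotes a proper closed connected subgroup of $G$, possibly trivial, and $\Omega \subset G$ denotes a compact set. We begin with the diophantine lemma, whose proof is that of Silberman and Venkatesh \cite[Lemma 4.6]{Ma2} applied to the algebra $E$.

\begin{lemma}
\label{dioph}
There are $C_1 = C_1(S) > 0$ and $c_1 = c_1(\Omega) > 0$ with the following property. If $\rho \le c_1 e^{-C_1 \ell}$, then for any $g$ and $H$ there are $z, z' \in Z$ such that $\gamma z = z'$ for all $\gamma \in S^\ell \cap \Omega \cap gHB_\rho$.
\end{lemma}

\begin{proof}
Let $D = \dim E$. The span of $\Ad H$ has dimension less than $D$. Indeed, if it were $E \otimes \R$ then $\operatorname{Lie} H$ would be an ideal. In that case $H$ would act trivially on the complementary ideal, on which $G$ does not act by scalars.

Fix one element $\gamma_0$ of our set, and let $E'$ be the algebra generated by 1 and the matrices $\Ad(\gamma_0^{-1} \gamma)$. It is spanned by monomials of length at most $D$ in these matrices. Each such monomial is bounded, and lies within $O(\rho)$ of $\Ad H$. If we write any $D$ of them as vectors in a fixed rational basis, the $D \times D$ minors are therefore $O(\rho)$. If $r \ge 2$ is a common denominator for the entries of $\Ad S$, these minors also lie in $r^{-2\ell D^2} \Z$. With $C_1 = 2D^2 \log r$ and $c_1$ small, they must vanish. Hence $E' \neq E$, and we may take $z$ to be a fixed point of $\Lambda(E')$ and $z' = \gamma_0 z$.
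\end{proof}

We say that a positive measure $\nu$ of mass at most 1 is $\kappa$-diffuse at scale $\delta$ if it is supported in $\Omega$ and
\[
\nu( gHB_\rho ) \le C \rho^\kappa \quad \text{for all $g$, all $H$, and all $\rho \ge \delta$.}
\]
Here $\Omega$ and $C$ are fixed as $\delta \to 0$. They may affect implied constants and how small $\delta$ must be, but they will not affect any exponent. Translations by elements of a compact set are uniformly bi-Lipschitz on either side. Diffuseness is therefore preserved by inversion and convolution, after enlarging $\Omega$ and $C$. We write $\nu_\delta(x) = \nu(xB_\delta) / |B_\delta|$, and let $\cN(A, \delta)$ be the least number of balls of radius $\delta$ that cover $A$.

We shall use two results on product sets. The first is the product theorem \cite[Theorem 1.2]{HdS}.

\begin{theorem}[He--de Saxc\'e]
\label{product}
There is a neighbourhood $\cU$ of the identity in $G$ such that for every $\kappa > 0$ there is $\epsilon_0 > 0$ for which the following holds when $\delta$ is small. Let $A \subset \cU$ satisfy
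\begin{enumerate}
\item[(i)] $\cN(A, \delta) \le \delta^{-d + \kappa}$;
\item[(ii)] $\cN(AH/H, \rho) \ge \delta^{\epsilon_0} \rho^{-\kappa}$ for all normal $H$ and all $\rho \ge \delta$;
\item[(iii)] for every $H$, some point of $A$ has distance greater than $\delta^{\epsilon_0}$ from $H$.
\end{enumerate}
Then $\cN(A^3, \delta) \ge \delta^{-\epsilon_0} \cN(A, \delta)$.
\end{theorem}

The second is Tao's form of the Balog--Szemer\'edi--Gowers theorem \cite[Section 5]{Ta}. Let $K \ge 2$, and let $A$ and $A'$ be nonempty open precompact sets with $\| 1_A * 1_{A'} \|_2^2 \ge K^{-1} |A|^{3/2} |A'|^{3/2}$. Then there are $x \in G$ and a symmetric set $\cH$ such that $\cH^2$ is covered by $K^{O(1)}$ translates of $\cH$, and
\[
|\cH| \le K^{O(1)} |A|, \qquad |A \cap x\cH| \ge K^{-O(1)} |A|.
\]
These give the usual flattening lemma.

\begin{lemma}
\label{flatten}
There is $\epsilon = \epsilon(\kappa) > 0$ such that, if $\sigma$ is $\kappa$-diffuse at a small scale $\delta$ and $\| \sigma_\delta \|_2 \ge \delta^{-1/8}$, then $\| (\sigma * \sigma)_\delta \|_2 \le \delta^\epsilon \| \sigma_\delta \|_2$.
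\end{lemma}

\begin{proof}
Suppose not, and let $M = \| \sigma_\delta \|_2$. We write $\lessapprox$ and $\approx$ for relations that hold up to a factor $\delta^{-O(\epsilon)}$. Partition $\Omega$ into cells of radius at most $\delta$ around the points of a maximal $\delta$-separated set. The cells of mass at most $\delta^d$ contribute $O(1)$ to $\| (\sigma * \sigma)_\delta \|_2$. For $1 \le i \ll \log (1/\delta)$, let $\sigma^i$ be the restriction of $\sigma$ to the cells whose mass lies in $(2^{i-1} \delta^d, 2^i \delta^d]$, and let $A_i$ be the $C_2\delta$-neighbourhood of their union. For suitable constants $C_2$ and $C_3$,
\[
(\sigma^i * \sigma^j)_\delta \ll 2^{i+j} \, 1_{A_i} * 1_{A_j}, \qquad 2^i 1_{A_i} \ll \sigma_{C_3 \delta}.
\]
In particular, $2^i |A_i| \ll 1$ and $2^i |A_i|^{1/2} \ll M$. For some $i$ and $j$ we have $M \lessapprox 2^{i+j} \| 1_{A_i} * 1_{A_j} \|_2$. Young's inequality, applied in both orders, then gives
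\[
2^i \approx 2^j \approx M^2, \qquad |A_i| \approx |A_j| \approx M^{-2}, \qquad \| 1_{A_i} * 1_{A_j} \|_2^2 \approx M^{-6}.
\]

Let $\cH$ and $x$ be given by Tao's theorem. If we intersect $A_i \cap x\cH$ with a suitable ball of small fixed radius and translate it on the left to contain the identity, we obtain a set $A \subset \cU \cap \cH^2$ with $|A| \approx |AB_\delta| \approx M^{-2}$. Ruzsa's triangle inequality gives
\[
|A^3 B_\delta| \, |A| \le |A^3 A^{-1}| \, |A B_\delta| \le |\cH^8| \, |AB_\delta| \lessapprox |A|^2.
\]
Hence $\cN(A^3, \delta) \lessapprox \cN(A, \delta) \lessapprox \delta^{-d + 1/4}$. The normalized indicator function of $A$ is $\lessapprox$ a left translate of $\sigma_{C_3 \delta}$, so $|A \cap gHB_\rho| \lessapprox \rho^\kappa |A|$ for all $g$, $H$, and $\rho \ge \delta$. If $\epsilon$ is small in terms of $\kappa$, the set $A$ satisfies the hypotheses of Theorem \ref{product} with $\min(\kappa, 1/5)$ in place of $\kappa$, but not its conclusion.
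\end{proof}

To make use of flatness we need the following bound for matrix coefficients.

\begin{lemma}
\label{mixing}
There is a basis $W_1, \ldots, W_d$ of $\g$ such that, for any unitary representation $\tau$ of $G$, any smooth vector $u$, and any vector $v'$,
\[
\int_\Omega | \langle \tau(g) W_i u, v' \rangle |^2 dg \ll_\Omega \| u \| \, \| W_i u \| \, \| v' \|^2.
\]
\end{lemma}

\begin{proof}
A compact simple factor of $\g$ is spanned by elements $W$ that lie in a copy of $\mathfrak{su}(2)$. A noncompact one is spanned by elements $W$ such that $[W', W] = W$ for some $W'$. Choose the basis among these. By Fubini's theorem, it suffices to prove the bound for the integral over a compact subset of $SU(2)$, or of the connected $ax+b$ group. Let $v = Wu$.

For $SU(2)$, let $u_n$ and $v_n$ be the isotypic components for the representation of dimension $n$. Schur orthogonality bounds the integral by $\| v' \|^2 \sum n^{-1} \| v_n \|^2$, and the result follows from $\| v_n \| \ll n \| u_n \|$.

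For the $ax+b$ group, $v$ is orthogonal to the translation invariant vectors. Their orthogonal complement is a space of vector valued functions in $L^2(\R^\times, d\xi / |\xi|)$, on which $(a,b)$ acts by $v(\xi) \mapsto e^{ib\xi} v(a\xi)$ and $W$ acts by $i\xi$. Plancherel's theorem in $b$ gives
\[
\iint | \langle \tau(a,b) v, v' \rangle |^2 \, db \, \frac{da}{a^2} \le 2\pi \| v' \|^2 \int \| v(\xi) \|^2 \frac{d\xi}{\xi^2} \le 2\pi \| v' \|^2 \| u \| \, \| v \|. \qedhere
\]
\end{proof}

Let $L$ be the left regular representation of $G$. We say that $F \in L^2(G)$ has frequency $t$ if its spectral support for $\sqrt{\Delta}$ lies in $[t/2, 2t]$.

\begin{lemma}
\label{convbound}
There is $\epsilon_1 = \epsilon_1(\kappa) > 0$ with the following property. Fix $\phi \in C^\infty_c(G)$ with $0 \le \phi \le 1$. If $t$ is large, $F$ is a unit vector of frequency $t$, and $\nu$ is $\kappa$-diffuse at scale $\delta = t^{-2}$, then $\| L(\nu) (\phi F) \|_2 \le t^{-\epsilon_1}$.
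\end{lemma}

\begin{proof}
Let $f = \phi F$, and write $F = \Delta F'$. By elliptic regularity, the derivatives of $F'$ of order $k$ are $O_k(t^{k-2})$ in $L^2$ on compact sets. We may write $\phi \Delta = D_0 + \sum L(W_i) D_i$, where the $D_i$ are compactly supported differential operators of order at most 1. Thus $f = f_0 + \sum L(W_i) f_i$, with $\| f_i \|_2 \ll t^{-1}$ and $\| L(W_i) f_i \|_2 \ll 1$. Lemma \ref{mixing} now gives
\begin{equation}
\label{coeff}
\int_\Omega | \langle L(g) f, f \rangle |^2 dg \ll_\Omega t^{-1}
\end{equation}
for any compact $\Omega$. We also have $\| L(g) f - f \|_2 \ll \delta t$ for $g \in B_\delta$.

Let $\check{\nu}$ be the image of $\nu$ under inversion. We have $\| (\check{\nu} * \nu)_\delta \|_2 \ll \delta^{-d/2}$. By repeated use of Lemma \ref{flatten}, there is $i$, bounded in terms of $\kappa$, such that $\sigma = (\check{\nu} * \nu)^{*2^i}$ satisfies $\| \sigma_\delta \|_2 \le \delta^{-1/8} = t^{1/4}$. The spectral theorem and (\ref{coeff}) give
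\[
\| L(\nu) f \|_2^{2^{i+1}} \le \langle L(\sigma) f, f \rangle = \int \sigma_\delta(g) \langle L(g) f, f \rangle \, dg + O(t^{-1}) \ll t^{-1/4}. \qedhere
\]
\end{proof}

We now fix a smooth, compactly supported kernel $b$ of type $(S,c,n)$. Implied constants may depend on $b$, but $\kappa$, $\epsilon_1$, and $\epsilon_2$ will depend only on $S$ and $c$. By the Schur test, $b$ is a contraction on $L^2(G)$. Choose $\Omega$ so that $b$ is supported in $\Omega \times \Lambda$. Let $b_k$ be the kernel of $b^k$, and let $\nu^k_x = \sum_\gamma b_k(x,\gamma) \delta_\gamma$. If $b_k(x,\gamma) \neq 0$ then $x$ and $\gamma x$ lie in $\Omega$, so $\nu_x^k$ is a measure of mass at most 1 on $\Omega \Omega^{-1}$. As $\Lambda$ acts by isometries, changing one factor at a time gives
\begin{equation}
\label{lipschitz}
\sum_\gamma | b_k(x,\gamma) - b_k(x',\gamma) | \ll k \dist(x,x').
\end{equation}

\begin{lemma}
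\label{diffuse}
Let $\kappa = c / (4C_1(d+1))$ and $k = \lfloor (\log t) / (C_1 n) \rfloor$. For large $t$, the measures $\nu_x^k$ are $\kappa$-diffuse at scale $t^{-2}$, uniformly in $x$.
\end{lemma}

\begin{proof}
Let $z, z' \in Z$ and $l \ge 1$, and let $h(x) = \nu_x^l ( \{ \gamma : \gamma z = z' \} )$. We have
\[
\int_G h(x) \, dx = \langle b^l 1_{\Omega \times \{z'\}}, 1_{\Omega \times \{z\}} \rangle \le |\Omega| e^{-cnl}.
\]
By (\ref{lipschitz}), $h$ is $O(l)$-Lipschitz, so its integral is $\gg l^{-d} (\sup h)^{d+1}$. It follows that
\begin{equation}
\label{escape}
\nu_x^l ( \{ \gamma : \gamma z = z' \} ) \ll e^{-cnl / (2d+2)}
\end{equation}
for all $x$, $z$, and $z'$.

Let $\rho \ge t^{-2}$. We may assume that $\rho$ is small. Let $l = \lfloor \log(1/\rho) / (2C_1 n) \rfloor$, so that $1 \le l \le k$ and $e^{-C_1 nl} \ge \rho^{1/2}$. We have
\[
\nu_x^k( gHB_\rho ) = \int \nu^l_{\gamma x}( gHB_\rho \gamma^{-1} ) \, d\nu_x^{k-l}(\gamma).
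\]
As $\gamma$ is bounded, $gHB_\rho \gamma^{-1}$ lies in the $O(\rho)$-neighbourhood of a coset of $\gamma H \gamma^{-1}$. Lemma \ref{dioph} with $\ell = nl$, together with (\ref{escape}), shows that the integrand is $O(\rho^\kappa)$.
\end{proof}

We can now freeze the dependence of $b_k$ on $x$. Let $F$ be a unit vector of large frequency $t$, let $k$ be as in Lemma \ref{diffuse}, and let $0 < r < 1$. Define
\[
\overline{b}(x,\gamma) = \frac{1}{|B_r|} \int_{B_r} b_k(xg, \gamma) \, dg.
\]
This is a kernel, so (\ref{lipschitz}) and the Schur test give $\| b^k - \overline{b} \| \ll kr$ on $L^2(G)$. If $\phi$ is equal to 1 on $\Omega \Omega^{-1} \Omega B_1$, then
\[
|\overline{b} F(x)| \le \frac{1}{|B_r|} \int_\Omega \big| L( \check{\nu}^k_{y} ) (\phi F)(x) \big| \, dy.
\]
Lemmas \ref{convbound} and \ref{diffuse} therefore give $\| b^k F \|_2 \ll kr + r^{-d} t^{-\epsilon_1}$. Choosing $r = t^{-\epsilon_1 / (d+1)}$, we obtain $\| b^k F \|_2 \le t^{-\epsilon_2}$ for large $t$, where $\epsilon_2 = \epsilon_1 / (2d+2)$. As $b$ is self-adjoint, it follows that
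\begin{equation}
\label{dyadic}
\langle bF, F \rangle \le \| b^k F \|_2^{1/k} \le e^{-\epsilon n}, \qquad \epsilon = C_1 \epsilon_2.
\end{equation}

Finally, we sum over frequencies. Choose real even functions $\chi_j \in C^\infty_c(\R)$ with $\sum_{j \ge 0} \chi_j^2 = 1$, such that for $j \ge 1$ we have $\chi_j(x) = \chi_1(2^{1-j} x)$ and $\chi_j$ is supported in $2^{j-1} \le |x| \le 2^{j+1}$. Let $\Pi_j = \chi_j(\sqrt{\Delta})$. This operator commutes with left translations, and is the restriction to functions of $\chi_j(D)$, where $D$ is the Hodge--Dirac operator of $G$. If $\phi \in C^\infty_c(G)$ then $[D, \phi]$ is bounded, so $\| [e^{ixD}, \phi] \| \ll |x|$. Fourier inversion gives $\| [\Pi_j, b] \| \ll 2^{-j}$. For a unit vector $f$ and $J$ large, (\ref{dyadic}) implies that
\[
\langle bf, f \rangle = \sum_{j \ge 0} \langle \Pi_j b f, \Pi_j f \rangle \le \sum_{j < J} \| \Pi_j b f \|_2 + e^{-\epsilon n} + O(2^{-J}).
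\]
Each $\Pi_j b$ is compact by Rellich's theorem, so the first sum tends to zero when $f$ tends weakly to zero. Letting $J \to \infty$ gives $\ess(b) \le e^{-\epsilon n}$, which proves Proposition \ref{essbound}.

\section{Microlocal lifts}
\label{sec7}

We finish by proving Corollary \ref{que}. As $\Delta$ is a linear combination of Casimir elements of $G$ and $K_\infty$, we have $\Delta \psi_j = t_j^2 \psi_j$ with $t_j \to \infty$. The elliptic estimates for $\Delta$ give $\| D \psi_j \|_2 \ll_D t_j^{\deg D}$ for $D$ in the enveloping algebra. If $f$ is a polynomial on $\g^*$, let $\Op_j(f)$ be the symmetrization of $f(\xi / it_j)$. These operators commute with each other, and with functions in $C^\infty_c(X)$, up to terms whose matrix coefficients on $\psi_j$ are $O(t_j^{-1})$.

Let $X^+$ be the one point compactification of $X$, and let $\mathbb{S} \subset \g^*$ be the unit sphere. After passing to a subsequence, the usual construction of a microlocal lift gives a probability measure $\gm$ on $X^+ \times \mathbb{S}$ such that
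\[
\langle \phi \Op_j(f) \psi_j, \psi_j \rangle \to \int \phi(x) f(\xi) \, d\gm
\]
for all $f$ and all $\phi \in C^\infty_c(X) + \C$. Disintegrate it over $\mathbb{S}$ as $\gm = \int \gm_\xi \, d\omega(\xi)$. It suffices to show that $\gm_\xi|_X$ is a multiple of Haar measure for almost every $\xi$.

The functions $\Op_j(f) \psi_j$ are Hecke eigenfunctions with the same Satake parameters as $\psi_j$, and their mass converges on $X^+$ to $\int |f(\xi)|^2 \gm_\xi \, d\omega(\xi)$. Polynomials are dense in $L^2(\omega)$. By the Besicovitch differentiation theorem and a diagonal argument, almost every $\gm_\xi|_X$ is therefore a quantum limit of such functions, after normalizing them in $L^2$. It is absolutely continuous by Theorem \ref{main}.

Let $Q$ be a real, homogeneous, $G$-invariant polynomial on $\g^*$. Then $\Op_j(Q)$ is symmetric and central, and $\psi_j$ is an eigenfunction of it. Hence $\langle [ \Op_j(Q), \phi \Op_j(f) ] \psi_j, \psi_j \rangle = 0$. Multiplying by $t_j$ and taking the limit gives
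\[
\int f(\xi) \, (dQ(\xi) \phi)(x) \, d\gm = 0,
\]
where $dQ(\xi) \in \g$ acts as a vector field on $X$. Thus almost every $\gm_\xi|_X$ is invariant under $\exp( \R \, dQ(\xi) )$ for all such $Q$. By Moore's ergodicity theorem, it remains to find $Q$ for which this subgroup is unbounded.

Identify $\g^*$ with $\g$ by the Killing form. If the $\psi_j$ are $K_\infty$-invariant, then almost every $\xi$ is orthogonal to $\operatorname{Lie} K_\infty$, and we take $Q$ to be the Killing form. Otherwise, let $\xi_1$ be a nonzero component of $\xi$ in a simple factor. If the factor is complex, the real and imaginary parts of its Killing form give the directions $\xi_1$ and $i\xi_1$, and these cannot both generate bounded subgroups. If the factor is $\mathfrak{sl}_n(\R)$ with $n$ odd, the polynomials $\operatorname{tr} \xi_1^2$ and $\operatorname{tr} \xi_1^3$ give $\xi_1$ and the traceless part of $\xi_1^2$. If $\xi_1$ generates a bounded subgroup, then $\xi_1^2$ has both zero and a negative number as eigenvalues, so its traceless part generates an unbounded one. This completes the proof.

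\end{document}
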